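\documentclass[a4paper,10pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theoremABC}{Theorem}
\renewcommand{\thetheoremABC}{\Alph{theoremABC}}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}[defi]{Remark}
\theoremstyle{plain}
\newtheorem{theo}[defi]{Theorem}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{lemma}[defi]{Lemma}
\newtheorem{assumption}[defi]{Assumption}
\numberwithin{equation}{section}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Bcal}{\mathcal{B}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Tcal}{\mathcal{T}}
\newcommand{\Ahat}{\widehat{A}}
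\newcommand{\dbar}{\overline{\partial}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Loc}{\mathrm{Loc}}
\newcommand{\floor}[1]{\lfloor #1\rfloor}

\title[Atiyah--Hirzebruch vanishing for Lagrangians]{Atiyah--Hirzebruch vanishing for exact Lagrangians via rotating discs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the classical vanishing and rigidity theorems for compact group actions hold for the closed exact Lagrangians of a symmetric Liouville domain, whether or not they are invariant.

If a circle acts nontrivially on the domain, then every closed exact spin Lagrangian has vanishing $\Ahat$-genus and rigid elliptic genus. If a non-abelian compact connected group acts effectively, then all the higher $\Ahat$-genera vanish, so there are no exact Lagrangian tori. For example, the unit codisc bundle of a K3 surface has no nontrivial symplectic circle action.

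These results follow from a localization formula for non-invariant Lagrangians. We obtain it from a circle action on a space of holomorphic discs whose boundary condition turns with the boundary point.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{sec:intro}

Equivariant Lagrangian Floer homology takes as input a Hamiltonian action of a compact Lie group $G$, together with Lagrangians that $G$ preserves. In the exact setting, the group attached to a single Lagrangian $L$ is the equivariant homology of $L$ \cite{Caz}. Invariance is a fragile hypothesis: an arbitrarily small Hamiltonian isotopy can destroy it, while leaving ordinary Floer theory unchanged. On the other hand, if $G$ is connected then every Lagrangian is Hamiltonian isotopic to its translates. One is led to ask how much of the ambient symmetry is inherited by an \emph{arbitrary} Lagrangian.

The theory of transformation groups provides a sharp test. Atiyah and Hirzebruch \cite{AH} proved that a closed connected spin manifold with a nontrivial circle action has $\Ahat=0$. Browder and Hsiang \cite{BH} extended this to higher $\Ahat$-genera. Witten \cite{Wit} predicted, and Taubes and Bott--Taubes \cite{BT} proved, that the equivariant elliptic genus of such a manifold is constant. These theorems rest on localization at the fixed points of the circle and of its finite subgroups. A non-invariant Lagrangian carries no action, and may miss all these fixed sets.

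Hamiltonian actions have been brought into Floer theory in several ways:
\begin{itemize}
\item Equivariant Floer homology of invariant Lagrangians was constructed by Hendricks, Lipshitz and Sarkar \cite{HLS}, by Kim, Lau and Zheng \cite{KLZ}, and by Cazassus \cite{Caz}. It is compared with the Floer theory of the quotient in \cite{LLL,SC}. Teleman \cite{Tel} proposed to regard $G$ as acting on the whole Fukaya category.

\item Seidel \cite{Sei} attached an invertible operator to each Hamiltonian loop. For circle actions, McDuff and Tolman \cite{MT} studied it by localization. Its equivariant refinement is the shift operator \cite{BMO,Iri,LJ}. Katz and Liu \cite{KL} applied localization to discs with boundary on an invariant Lagrangian.

\item Discs whose boundary condition is a loop of Lagrangians were studied by Akveld and Salamon \cite{AS}. They define the relative Seidel morphism of Hu and Lalonde \cite{HL}, which Hu, Lalonde and Leclercq \cite{HLL} and Porcelli \cite{Por} applied to Lagrangian monodromy.

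\item Seidel and Solomon \cite{SS} excluded aspherical exact Lagrangians using a dilation, which is an infinitesimal symmetry of the Fukaya category. Li \cite{Li} excluded exact tori from a class of affine conic bundles.
\end{itemize}

In this paper we prove the theorems of Atiyah--Hirzebruch and Bott--Taubes for all closed exact spin Lagrangians in a Liouville domain with a circle action, together with a vanishing theorem for higher $\Ahat$-genera. To our knowledge, no such restriction on the Pontryagin numbers of a non-invariant Lagrangian was known. The analysis involved is light. Besides Gromov compactness and the implicit function theorem, the only input from Floer theory is the invertibility of the relative Seidel morphism modulo $2$.

\subsection{Outline of the construction}

Let $T=\rr/\zz$ act on the completion $M$ of a Liouville domain, let $L\subset M$ be exact, and let $k\geq1$. Consider the holomorphic discs $u\colon D\to M$ such that
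\begin{equation}\label{eq:boundary}
u(e^{2\pi it})\in (kt)\cdot L\quad\text{for all }t.
\end{equation}
Neither the rotations of $D$ nor the action on $M$ preserve this condition, but a diagonal combination of the two does. Moreover, evaluation at $1\in\partial D$ has odd degree onto $L$, because the Seidel morphism is invertible. So $L$ is dominated by a space with a true circle action. The fixed points of this action are the gradient half-lines of the moment map that run from a fixed component $F\subset M$ to $L$. In particular, they do not depend on $k$.

Localization now computes one intersection number on $L$ in infinitely many ways, one for each $k$. The answers involve the factorial ratios
\[
\prod_{w<0}(k|w|)!\Big/\prod_{w>0}(kw)!\,,
\]
where $w$ runs over the weights at $F$. If $F$ contributes, then these ratios are odd integers for all $k$, and this forces the weights to come in opposite pairs. These are exactly the weights one finds along an invariant Lagrangian. Discs fixed by finite subgroups then supply the identities needed to cancel the poles of an equivariant genus.

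\subsection{Statement of results}

Throughout, $W$ is a connected Liouville domain of dimension $2n>0$. Group actions on $W$ are smooth and symplectic; they need not preserve the Liouville form. Lagrangians are closed, connected and embedded in the interior. Exactness is automatic when $b_1(L)=0$. Coefficients are complex unless stated otherwise.

\begin{theoremABC}\label{th:A}
If a circle acts nontrivially on $W$, then every exact spin Lagrangian $L\subset W$ satisfies $\Ahat(L)=0$.
\end{theoremABC}

The \emph{higher $\Ahat$-genera} of $L$ are the numbers $\langle\Ahat(TL)\,\eta,[L]\rangle$, for $\eta$ pulled back from $H^*(B\pi_1(L))$.

\begin{theoremABC}\label{th:B}
Let $L\subset W$ be an exact spin Lagrangian. Assume that either
\begin{enumerate}
\item[(a)] a non-abelian compact connected Lie group acts effectively on $W$, or
\item[(b)] a circle acts nontrivially on $W$, and every element of $\pi_1(L)$ with finitely many conjugates has finite order.
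\end{enumerate}
Then all higher $\Ahat$-genera of $L$ vanish. In particular $[L]$ maps to zero in $H_n(B\pi_1(L);\qq)$, and $L$ is not aspherical.
\end{theoremABC}

As a consequence, the obstruction of Atiyah and Hirzebruch also applies to hidden symmetries, that is, to those which do not come from an action on the configuration space or on the real locus.

\begin{theoremABC}\label{th:C}
Let $Q$ be a closed connected spin manifold of positive dimension, and $G$ a nontrivial compact connected Lie group. Assume that $\Ahat(Q)\neq0$, or that $G$ is non-abelian and some higher $\Ahat$-genus of $Q$ is nonzero. Then $G$ has no effective
\begin{enumerate}
\item symplectic action on a compact fibrewise star-shaped domain in $T^*Q$;
\item symplectic action on $T^*Q$ preserving a Hamiltonian $\frac12|p|^2+V(q)$;
\item holomorphic action on a connected Stein manifold in which $Q$ is a component of the fixed set of an antiholomorphic involution.
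\end{enumerate}
\end{theoremABC}

In (3) the action need not be compatible with the involution.

We now state the localization formula behind these results. Write $H_T^*(pt)=\cc[\theta]$. Over a component $F$ of $M^T$ we have a weight decomposition
\[
TM|_F=TF\oplus\bigoplus_{w\neq0}E_w,\qquad r_w=\operatorname{rank}_\cc E_w .
\]
For a complex bundle $E$ with Chern roots $x_i$, put $e(E,y)=\prod_i(y+x_i)$. Let $\pi_F\colon U_F\to F$ be the unstable manifold of $F$ for the moment map. It is closed in $M$, so one can define
\[
\ell_F=(\pi_F)_*[L\cap U_F]\in H_*(F).
\]
For $s\in\qq$, let $M^s$ be the fixed set of the image of $s$ in $T$. For $\alpha\in H_T^*(M^s)$, set
\begin{equation}\label{eq:Loc}
\Loc_s(\alpha)=\sum_F(-1)^{\sum_{w<0}r_w\floor{sw}}
\left\langle\frac{\alpha|_F}{\prod_{w<0,\ sw\in\zz}e(E_w,w\theta)},\ \ell_F\right\rangle\in\cc[\theta^{\pm1}].
\end{equation}

\begin{theoremABC}\label{th:D}
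Let $T$ act nontrivially on $W$, and let $L\subset W$ be an exact spin Lagrangian.
\begin{enumerate}
\item If $\ell_F\neq0$, then $r_w=r_{-w}$ and $\big(\ch_i(E_{-w}^*)-\ch_i(E_w)\big)\cap\ell_F=0$ for all $w$ and $i$.
\item For all $s\in\qq$ and $\alpha\in H_T^*(M^s)$, $\Loc_s(\alpha)$ is a polynomial in $\theta$.
\item For $\alpha\in H_T^*(M)$, the constant term of $\Loc_0(\alpha)$ is the integral over $L$ of the ordinary class underlying $\alpha$.
\end{enumerate}
\end{theoremABC}

When $L$ is invariant one has $L\cap U_F=L\cap F$, and (3) is the Atiyah--Bott--Berline--Vergne formula on $L$.

Let $\varphi(z)=1/z+O(z)$ be an odd meromorphic function on $\cc$. Let $\varphi(L)$ be the genus with characteristic series $z\varphi(z)$, and put $K_\varphi(E)=\prod_i(x_i\varphi(x_i))^{1/2}$. The \emph{equivariant $\varphi$-genus} of $L$ is the meromorphic function
\begin{equation}\label{eq:f}
f_\varphi(\theta)=\sum_F\Big\langle K_\varphi(TF)\prod_{w<0}\prod_{x}\varphi(w\theta+x),\ \ell_F\Big\rangle,\qquad\theta\in\cc,
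\end{equation}
where $x$ runs over the Chern roots of $E_w$. The $\Ahat$-genus, the signature and the elliptic genera correspond to $\varphi=1/(2\sinh(z/2))$, $\varphi=\coth z$ and $\varphi=\sqrt{\wp-e_1}$ respectively \cite{HBJ}.

\begin{theoremABC}\label{th:E}
In the setting of Theorem~\ref{th:D}, let $\varphi$ be the signature or an elliptic genus. Then $f_\varphi$ is constant, equal to $\varphi(L)$. If every component of $M^{1/2}$ has real dimension less than $n$, then $\varphi(L)=0$.
\end{theoremABC}

The last assertion is the analogue of a theorem of Hirzebruch and Slodowy \cite{HS}. When the fixed points are isolated we also find that the intersection pairing between exact spin Lagrangians is induced from a diagonal lattice (Proposition~\ref{prop:isolated}).

\begin{remark}
The zero section of $T^*\cc P^2$ shows that Theorem~\ref{th:A} needs the spin hypothesis. The theorem also fails for immersions. A class of square $-16$ on a K3 surface defines a map to $\cc P^2$ which pulls $T\cc P^2\otimes_\rr\cc$ back to the complexified tangent bundle. By the Gromov--Lees theorem, K3 then has a Lagrangian immersion into $T^*\cc P^2$.
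\end{remark}

\begin{remark}
The obstruction cannot be read off from the wrapped Fukaya category of $W$. There are smooth spin manifolds $Q$ homotopy equivalent to $\mathbb{H}P^2$ with $\Ahat(Q)\neq0$ \cite{EK}. The wrapped Fukaya categories of $T^*Q$ and $T^*\mathbb{H}P^2$ are derived equivalent \cite{Abo}, but only the second codisc bundle has a nontrivial circle action.
\end{remark}

We do not claim that $L$ itself carries a circle action. Our argument also leaves open the case of monotone Lagrangians in closed manifolds, where discs can bubble.

\subsection{Organization of the paper}

Section~\ref{sec:algebra} contains the algebraic statement about factorial ratios.

In Section~\ref{sec:Morse} we fix the setting and define the classes $\ell_F$.

In Section~\ref{sec:discs} we construct and orient the moduli spaces.

In Section~\ref{sec:loc} we localize on them and prove Theorem~\ref{th:D}.

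Theorems~\ref{th:A}, \ref{th:B} and \ref{th:E} are proved in Section~\ref{sec:genera}.

Finally, Section~\ref{sec:applications} treats hidden symmetries and isolated fixed points.

\section{Factorial ratios}
\label{sec:algebra}

Let $F$ be a connected space with the homotopy type of a finite complex. Let $E_w$, for $w\in\zz\setminus\{0\}$, be complex vector bundles on $F$ of ranks $r_w$, almost all zero. Call this family \emph{balanced} if $\sum_w wr_w=0$. For $k\geq1$ and a variable $\hbar$ of degree two, put
\begin{equation}\label{eq:Gamma}
\Gamma_k=\prod_{w>0}\prod_{j=1}^{kw}\frac{e(E_{-w},-j\hbar)}{e(E_w,j\hbar)} .
\end{equation}
For a balanced family $\Gamma_k$ is homogeneous of degree zero, so it lies in $H^*(F)[\hbar^{-1}]$.

\begin{prop}\label{prop:algebra}
Assume that the family is balanced. Let $\ell\in H_*(F)$ be nonzero, and suppose that for each $k\geq1$ there is an odd integer $d_k$ with $\Gamma_k\cap\ell=d_k\ell$. Then
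\[
r_w=r_{-w}\quad\text{and}\quad\big(\ch_i(E_{-w}^*)-\ch_i(E_w)\big)\cap\ell=0
\]
for all $w$ and $i$. Moreover $d_k=1$ for even $k$.
\end{prop}

\begin{proof}
\textbf{Ranks.} For $w>0$ put $n_w=r_{-w}-r_w$. The constant term of $\Gamma_k$ is
\[
(-1)^{k\sum_{w>0}wr_{-w}}\,C_k,\qquad C_k=\prod_{w>0}\big((kw)!\big)^{n_w}.
\]
It equals $d_k$, so $C_k$ is an odd integer. Following Landau \cite{Lan}, consider the right-continuous step function
\[
\Delta(y)=\sum_{w>0}n_w\floor{wy}.
\]
It is $1$-periodic because the family is balanced. By Legendre's formula, the $p$-adic valuation of $C_k$ is $\sum_{i\geq1}\Delta(k/p^i)$.

If $p$ exceeds $|w|$ whenever $r_w\neq0$, and $k<p$, only the first term of this sum can be nonzero. Hence $\Delta(k/p)\geq0$. These fractions are dense in $[0,1]$, so $\Delta\geq0$ everywhere. Since each $C_k$ is odd, $\Delta$ then vanishes at all dyadic rationals, and so $\Delta=0$. If $w$ were the largest integer with $n_w\neq0$, we would have $\Delta(1/w)=n_w\neq0$. Thus all $n_w$ vanish. It follows that $C_k=1$, and that $d_k=1$ for even $k$.

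\textbf{Chern characters.} Let $R$ be the quotient of $H^{\mathrm{even}}(F)$ by the annihilator of $\ell$. For $i\geq1$ let $\delta_{w,i}\in R$ be the class of $\ch_i(E_{-w}^*)-\ch_i(E_w)$. We have $\Gamma_k/d_k=1$ in $R[\hbar^{-1}]$. The coefficient of $\hbar^{-i}$ in the logarithm of this identity gives
\[
\sum_{w>0}\delta_{w,i}\sum_{j=1}^{kw}j^{-i}=0 .
\]
Subtracting the identities for $k$ and $k+1$, we get
\[
\sum_{w>0}\delta_{w,i}\sum_{j=1}^{w}(kw+j)^{-i}=0\quad\text{for all }k\geq1 .
\]
The left side is a rational function of $k$, so it vanishes identically. If $w$ were the largest integer with $\delta_{w,i}\neq0$, this function would have a pole at $k=-1/w$. This proves the claim for $w>0$, and the case $w<0$ follows by dualizing.
\end{proof}

\begin{remark}\label{rem:replace}
We use the conclusion as follows. In any expression that is paired with $\ell$, the Chern roots of $E_w$ may be replaced by the negatives of those of $E_{-w}$.
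\end{remark}

\section{Morse theory of the moment map}
\label{sec:Morse}

\subsection{Exact setting}

Let a compact connected group $G$ act symplectically on $(W,\omega=d\lambda)$. Since $G$ acts trivially on cohomology, $g\mapsto[g^*\lambda-\lambda]$ is a continuous homomorphism $G\to H^1(W;\rr)$. It vanishes by compactness. So the average of $\lambda$ over $G$ differs from $\lambda$ by an exact form, and its Liouville vector field still points outward. We may therefore assume that $\lambda$ is invariant, without changing which Lagrangians are exact.

The action then extends to the completion $M=W\cup([1,\infty)\times\partial W)$, which is $G$-exact and $G$-convex at infinity in the terminology of \cite{Caz}. Let $\rho$ be the radial coordinate on the end. Fix an invariant compatible almost complex structure $J$ which is cylindrical on the end, with $d\rho\circ J=-\lambda$.

Let $T=\rr/\zz\subset G$ be a circle acting nontrivially, with generating vector field $X$. The function $\mu=\lambda(X)$ satisfies
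\[
\iota_X\omega=-d\mu,\qquad\nabla\mu=-JX .
\]
It is Morse--Bott, its critical set is $M^T$, and its Hessian on $E_w$ has the sign of $w$. There are finitely many fixed components. Since $X$ vanishes on them, \emph{the only possible critical value of $\mu$ is zero}. On the end we have
\begin{equation}\label{eq:radial}
d\rho(\nabla\mu)=\mu ,
\end{equation}
and $\mu/\rho$ is bounded. Hence the flow $\Phi^\tau$ of $\nabla\mu$ is complete.

\subsection{Unstable manifolds}

For a component $F$ of $M^T$, let $U_F$ be the set of points $y$ such that $\Phi^\tau(y)$ converges to a point $\pi_F(y)\in F$ as $\tau\to-\infty$.

\begin{prop}\label{prop:closed}
The $U_F$ are pairwise disjoint $T$-invariant submanifolds, closed as subsets of $M$. The maps $\pi_F$ are smooth equivariant homotopy equivalences. The normal bundle of $U_F$ restricts over $F$ to $\bigoplus_{w<0}E_w$, so $U_F$ is cooriented.
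\end{prop}

\begin{proof}
The set $U=\{y:\mu(\Phi^\tau y)\geq0\text{ for all }\tau\leq0\}$ is closed and contains every $U_F$. Let $M_R=W\cup\{\rho\leq R\}$. By \eqref{eq:radial}, the backward trajectory of a point $y\in U\cap M_R$ stays in $M_R$. On this compact set $|\nabla\mu|^2\geq c|\mu|$ for some $c>0$, because $\mu$ is Morse--Bott and vanishes on its critical set. So $\mu$ decays exponentially along the backward trajectory, whose length is at most $2\sqrt{\mu(y)/c}$.

It follows that $\Phi^\tau$ converges locally uniformly on $U$ to a continuous map $U\to M^T$. The preimage of $F$ is $U_F$, which is therefore closed. By the length bound, $U_F$ agrees near $F$ with the local unstable manifold. The remaining assertions follow from the unstable manifold theorem and invariance under the flow.
\end{proof}

To treat Theorems~\ref{th:A} and \ref{th:B} together, we carry along a cohomology class on $L$.

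\begin{assumption}\label{ass}
The Lagrangian $L\subset W$ is exact and has a fixed orientation and spin structure. A class $\eta\in H^*(L)$ is given. Either $\eta=1$, or $\eta$ is pulled back from $B\pi_1(L)$ and one of the following holds:
\begin{enumerate}
\item[(a)] $G=SU(2)$ and $T$ is a maximal torus;
\item[(b)] every element of $\pi_1(L)$ with finitely many conjugates has finite order.
\end{enumerate}
\end{assumption}

After a small Hamiltonian isotopy, $L$ is transverse to every $U_F$. Then $Z_F=L\cap U_F$ is a closed oriented manifold.

\begin{defi}\label{def:ell}
The class $\ell_F\in H_*(F)$ is defined by
\[
\langle\beta,\ell_F\rangle=\int_{Z_F}\pi_F^*\beta\cdot\eta,\qquad\beta\in H^*(F).
\]
\end{defi}

For $\eta=1$ this is the class of the introduction. From now on, $\Loc_s$ and $f_\varphi$ are formed with these more general classes. If $i_F\colon U_F\to M$ is the inclusion, then
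\begin{equation}\label{eq:Gysin}
\big\langle(i_F)_!\pi_F^*\beta\cdot\eta,[L]\big\rangle=\langle\beta,\ell_F\rangle .
\end{equation}
In particular $\ell_F$ does not depend on the isotopy.

\section{Rotating discs}
\label{sec:discs}

We work under Assumption~\ref{ass} and fix an integer $k\geq1$.

\subsection{Construction}

Let $\Bcal$ be the space of smooth maps $u\colon D\to M$ satisfying \eqref{eq:boundary}. Each $u\in\Bcal$ has a \emph{boundary loop}
\[
\gamma_u\colon\rr/\zz\to L,\qquad\gamma_u(t)=(-kt)\cdot u(e^{2\pi it}).
\]
Let $S$ be a second copy of $\rr/\zz$. It acts on $\Bcal$ by
\begin{equation}\label{eq:action}
(a\cdot u)(z)=(ka)\cdot u(e^{-2\pi ia}z).
\end{equation}
We have $\gamma_{a\cdot u}(t)=\gamma_u(t-a)$. The map $\ev(u)=u(0)$ is equivariant with respect to the homomorphism $S\to T$, $a\mapsto ka$. Accordingly we write $H_S^*(pt)=\cc[\hbar]$ with $\theta=k\hbar$.

The group $S$ acts on $D\times M$ by $a\cdot(z,y)=(e^{2\pi ia}z,(ka)\cdot y)$. It therefore acts complex linearly on the sections of $\Lambda^{0,1}T^*D\otimes_\cc TM$ with compact support in $\operatorname{int}(D)\times M$. We call these sections \emph{perturbations}. The equation
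\begin{equation}\label{eq:CR}
\dbar_Ju(z)=v(z,u(z))
\end{equation}
for a map $u\in\Bcal$ and a perturbation $v$ is $S$-invariant.

\begin{lemma}\label{lem:compact}
If $v$ ranges over a compact subset of a finite dimensional space of perturbations, then the solutions $(u,v)$ of \eqref{eq:CR} form a $C^\infty$-compact set.
\end{lemma}

\begin{proof}
By the maximum principle, the images of the solutions lie in a fixed compact set. Since $\lambda$ is invariant and $L$ is exact,
\[
\int_Du^*\omega=\int\gamma_u^*\lambda+k\int_0^1\mu(\gamma_u(t))\,dt\leq k\max_L\mu .
\]
As $\dbar_Ju$ is bounded, so is the energy. The graph of $u$ is pseudoholomorphic in $D\times M$, with boundary on a fixed compact totally real submanifold, so Gromov's compactness theorem applies \cite{Gro,MS}. A bubble would be a nonconstant $J$-holomorphic sphere, or a nonconstant $J$-holomorphic disc with boundary on one translate of $L$. Exactness excludes both.
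\end{proof}

We do not try to achieve equivariant transversality. Instead we use a finite dimensional thickening, which is an elementary case of a global Kuranishi chart \cite{AMS}.

\begin{prop}\label{prop:thick}
There are a finite dimensional $S$-invariant complex space $V$ of perturbations and an invariant open ball $B\subset V$ about $0$ such that
\[
\widetilde\Tcal=\{(u,v)\in\Bcal\times B\ :\ \eqref{eq:CR}\text{ holds}\}
\]
is cut out transversely. It is a smooth $S$-manifold, and the projection $\sigma\colon\widetilde\Tcal\to B$ is equivariant and proper.
\end{prop}

\begin{proof}
Let $u$ be a solution with $v=0$. Its graph is embedded, so the restrictions of perturbations to the graph are dense in $L^p$. Every perturbation is a limit of finite sums of $S$-eigenvectors. Hence finitely many eigenvectors span the cokernel of the linearized operator at $u$, and at all nearby solutions. By Lemma~\ref{lem:compact}, one space $V$ works for all solutions with $v=0$, and then for all solutions with $v$ in a small ball $B$. The same lemma gives properness.

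By elliptic regularity, the smooth structure on $\widetilde\Tcal$ does not depend on the Sobolev completion of $\Bcal$. The action \eqref{eq:action} is of class $C^r$ as a map $S\times W^{l+r,p}\to W^{l,p}$. It is therefore smooth on $\widetilde\Tcal$.
\end{proof}

\begin{defi}
Let $\Tcal$ be the union of the components of $\widetilde\Tcal$ on which the linearization of \eqref{eq:CR} in $u$ has index $n$. If $\eta\neq1$, we keep only those on which, in addition, $\gamma_u$ has finite order in $\pi_1(L)$. For $m\geq1$, let $\Tcal^m$ and $V^m$ be the fixed sets of the subgroup $\zz/m\subset S$.
\end{defi}

Put $s=k/m$. For $(u,v)\in\Tcal^m$, the loop $\gamma_u$ is $1/m$-periodic and $u(0)\in M^s$.

\subsection{Orientations}\label{ssec:orient}

A spin structure on $L$ orients moduli spaces of discs \cite[Chapter~8]{FOOO}. The signs will matter, so we give a version of this construction which is visibly equivariant.

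Let $E\to D$ be a complex bundle of rank $n$, and let $\Lambda\subset E|_{\partial D}$ be a totally real subbundle of rank $n$ with a frame. Let
\[
\Dcal\colon W^{1,2}(E)\to L^2(\Lambda^{0,1}T^*D\otimes E)
\]
be a real Cauchy--Riemann operator, with no boundary condition imposed. It is surjective, by unique continuation for its adjoint. Use the frame to expand the boundary value of a section as $\sum_j\xi_je^{2\pi ijt}$, with $\xi_j\in\cc^n$. Let $\Hcal\subset W^{1/2,2}(\partial D,\cc^n)$ be the closed span of the modes $j>0$. For $c\in[0,1]$ put
\[
\Pcal_c\,\xi=\Big(\Dcal\xi,\ \sum_{j>0}\big(\xi_j-c\,\overline{\xi_{-j}}\big)e^{2\pi ijt},\ \operatorname{Im}\xi_0\Big)\in L^2\oplus\Hcal\oplus\rr^n .
\]

Each $\Pcal_c$ is Fredholm. Indeed, up to a compact operator $\Dcal$ is $\dbar$ in a trivialization of $E$, and this trivialization differs from the frame by a smooth loop in $GL_n(\cc)$. On $\ker\dbar$, the positive modes are then given by a Toeplitz operator, which is Fredholm. The negative modes are given by a Hankel operator, which is compact.

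The last two components of $\Pcal_1$ form a surjection whose kernel consists of the sections with boundary values in $\Lambda$. So $\Pcal_1$ has the kernel and cokernel of the usual boundary value problem. Now deform $c$ to $0$, and deform $\Dcal$ linearly to a complex linear Cauchy--Riemann operator $\Dcal'$. We arrive at the complex linear Fredholm operator
\begin{equation}\label{eq:A}
\Acal\xi=\big(\Dcal'\xi,\ (\xi_j)_{j\geq0}\big),
\end{equation}
followed by the projection that forgets $\operatorname{Re}\xi_0$. Thus
\begin{equation}\label{eq:ind}
\operatorname{ind}\Pcal_1\cong\rr^n+\operatorname{ind}\Acal ,
\end{equation}
and we orient the left side using the complex orientation of $\operatorname{ind}\Acal$. The choices of $\Dcal'$ form a convex set, so the orientation depends only on the homotopy class of the frame.

\begin{prop}\label{prop:orient}
The spin structure of $L$ determines an orientation of each $\Tcal^m$.
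\end{prop}

\begin{proof}
Let $(u,v)\in\Tcal^m$, and regard $\gamma_u$ as a loop defined on $\rr/\frac1m\zz$. Choose an oriented frame of $TL$ along this loop which lifts to a closed loop in the spin bundle. For $n\geq3$ it is unique up to homotopy. For $n<3$, first add the standard operator on the trivial pair $(\cc^2,\rr^2)$.

Applying the differential of $kt\in T$ at time $t$ gives a frame of the boundary condition in $u^*TM$. In this frame, $\zz/m$ acts on boundary values by translating $t$. So the operators $\Pcal_c$ are $\zz/m$-equivariant, and so is $\Acal$ if we choose $\Dcal'$ equivariant. The invariant part of \eqref{eq:ind} orients the invariant part of the index, continuously in $(u,v)$. The tangent space of $\Tcal^m$ is the sum of this virtual space and the complex space $V^m$.
\end{proof}

\subsection{The degree of the boundary evaluation}

Let $v\in B$ be a regular value of $\sigma$, and put $\widetilde\Ncal=\sigma^{-1}(v)\subset\widetilde\Tcal$. This is a finite union of closed manifolds. By passing to graphs, it is a regular moduli space of holomorphic sections of the Hamiltonian fibration over $D$ defined by the loop $t\mapsto kt$. Let $b_t\colon\widetilde\Ncal\to L$ be the map $u\mapsto\gamma_u(t)$. We use the following known result.

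\begin{theo}[Hu--Lalonde \cite{HL}, Hu--Lalonde--Leclercq {\cite[Sections~2--4]{HLL}}]\label{th:HLL}
For a closed weakly exact Lagrangian $L$ and a Hamiltonian loop, the relative Seidel morphism $(b_{1/2})_*\,b_0^!$ is an automorphism of the mod $2$ homology of $L$, with coefficients extended by a Novikov variable that records the index.
\end{theo}

The inverse is the morphism of the reverse loop. The noncompactness of $M$ plays no role: one can cut off the Hamiltonian away from $T\cdot L$, and the maximum principle confines all curves to a compact set. See \cite{Por} for these moduli spaces in Liouville manifolds.

\begin{prop}\label{prop:odd}
The degree $d_k$ of $b_0$ on the closed oriented $n$-manifold $\Ncal=\widetilde\Ncal\cap\Tcal$ is odd.
\end{prop}

\begin{proof}
The maps $b_t$ are homotopic. So the morphism of Theorem~\ref{th:HLL} is the intersection product with the class $(b_0)_*[\widetilde\Ncal]$. If $b_0$ had even degree on the $n$-dimensional part of $\widetilde\Ncal$, this class would lie in degrees less than $n$, and the morphism would be nilpotent. This proves the claim when $\eta=1$.

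In case (b) of Assumption~\ref{ass}, consider an $n$-dimensional component on which $b_0$ has odd degree. The image of its fundamental group has finite index in $\pi_1(L)$, and commutes with $[\gamma_u]$. Hence $[\gamma_u]$ has finitely many conjugates, and so has finite order. The $n$-dimensional components that we discarded therefore have even degree.

In case (a), contract the loop $t\mapsto kt$ through based loops $g_t$ in $SU(2)$. For the boundary conditions $g_tL$, define $\gamma_u(t)=g_t^{-1}u(e^{2\pi it})$. The proof of Lemma~\ref{lem:compact} applies uniformly in this family. A generic path of perturbations from $v$ to $0$ then gives a compact cobordism over $L$, from $\widetilde\Ncal$ to the space of $J$-holomorphic discs with boundary on $L$. These discs are constant and regular, and form a copy of $L$. The index and the free homotopy class of $\gamma_u$ are locally constant on the cobordism. So $\Ncal$ has degree $1$ modulo $2$.
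\end{proof}

\subsection{Equivariant integrals}

\begin{lemma}\label{lem:eta}
The pullback of $\eta$ by $u\mapsto\gamma_u(0)$ has an extension $\tilde\eta\in H_S^*(\Tcal)$ whose restriction to $\Tcal^S$ does not involve $\hbar$.
\end{lemma}

\begin{proof}
We may assume $\eta\neq1$. Put $\pi=\pi_1(L)$. Let $\mathcal L$ be the space of contractible free loops in $B\pi$, with the circle acting by rotation. The inclusion of the constant loops $B\pi\to\mathcal L$ is equivariant and is a weak equivalence, with inverse given by evaluation. So the equivariant cohomology of $\mathcal L$ is $H^*(B\pi)[\hbar]$. We regard a class on $B\pi$ that pulls back to $\eta$ as a constant polynomial in this ring.

On a component of $\Tcal$ where $\gamma_u$ has order $r$, the loops $t\mapsto\gamma_u(rt)$ define a map to $\mathcal L$. It is equivariant for the $r$-fold cover of $S$, and passing to this cover does not change equivariant cohomology over $\cc$. Define $\tilde\eta$ by pullback. On $\Tcal^S$ the loops $\gamma_u$ are constant, which gives the last assertion.
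\end{proof}

\begin{defi}
Let $\Theta$ be an equivariant Thom class of $V^m$ with compact support in $B\cap V^m$. For $s=k/m$ and $\alpha\in H_T^*(M^s)$, put
\[
I_{k,m}(\alpha)=\int_{\Tcal^m}\sigma^*\Theta\cdot\ev^*\alpha\cdot\tilde\eta\ \in\ \cc[\hbar].
\]
\end{defi}

The integrand has compact support because $\sigma$ is proper. For $m=1$, the ordinary class underlying $\sigma^*\Theta$ is Poincar\'e dual to $\Ncal$. Also $\ev$ is homotopic to $b_0$ as a map to $M$. Therefore
\begin{equation}\label{eq:constant}
I_{k,1}(\alpha)\big|_{\hbar=0}=d_k\,\langle\alpha\,\eta,[L]\rangle ,
\end{equation}
where on the right $\alpha$ stands for its underlying ordinary class.

\section{Localization}
\label{sec:loc}

\subsection{Fixed discs}

An $S$-fixed $J$-holomorphic disc has the form
\[
u_y\big(e^{2\pi(\tau+it)}\big)=(kt)\cdot\Phi^{k\tau}(y),\qquad\tau\leq0,
\]
where $y=u_y(1)$ lies in some $U_F$. Conversely, for $y\in U_F$ this formula defines a holomorphic disc with $u_y(0)=\pi_F(y)$, by removal of singularities. It satisfies \eqref{eq:boundary} exactly when $y\in L$, and its boundary loop is then constant. So the $S$-fixed points of $\widetilde\Tcal$ with $v=0$ form the disjoint union of the $Z_F$.

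Write $E_w[j]$ for the bundle $\pi_F^*E_w$ over $Z_F$, with $S$ acting with weight $j$.

\begin{lemma}\label{lem:index}
Along $Z_F$, the $S$-invariant part of the linearized boundary value problem is surjective, with kernel $TZ_F$. The $\zz/m$-invariant part of its index bundle is
\begin{equation}\label{eq:index}
TZ_F+\sum_{w>0}\ \sum_{0<j\leq sw}E_w[mj]-\sum_{w<0}\ \sum_{sw<j<0}E_w[mj]
\end{equation}
as an oriented virtual $S$-bundle. Here $j$ runs over integers, $Z_F$ has its intersection orientation, and the other terms have their complex orientations.
\end{lemma}

\begin{proof}
Since $\gamma_{u_y}$ is constant, we may use a constant frame in Proposition~\ref{prop:orient}. The construction of Section~\ref{ssec:orient} is then $S$-equivariant. It makes sense in families over $Z_F$, with $\rr^n$ replaced by $TL$. So \eqref{eq:ind} splits into a fixed part and a moving part, which we treat separately.

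\textbf{Moving part.} Radial parallel transport for an invariant Hermitian connection identifies $u_y^*TM$ equivariantly with $D\times T_{\pi_F(y)}M$. Take $\Dcal'=\dbar$ in this trivialization. For $\zeta\in E_w$ and $l\geq0$, the holomorphic section $z^l\zeta$ has the single Fourier mode $l-kw$ in our rotating frame. The group $S$ acts on the mode $j$ with weight $-j$. From \eqref{eq:A} we read off
\[
\ker\Acal=\bigoplus_{w>0}\ \bigoplus_{0<j\leq kw}E_w[j],\qquad
\operatorname{coker}\Acal=\bigoplus_{w<0}\ \bigoplus_{kw<j\leq0}E_w[j].
\]
Keeping the nonzero weights divisible by $m$ gives the last two terms of \eqref{eq:index}.

\textbf{Fixed part.} For any $y\in U_F$, let $\Dcal$ be the linearized operator at $u_y$, with no boundary condition. It is surjective on $S$-invariant sections. Its invariant kernel consists of the solutions of the linearized gradient equation that stay bounded as $\tau\to-\infty$. Evaluation at $z=1$ identifies this kernel with $T_yU_F$. For $y\in Z_F$, the invariant boundary value problem thus has the same kernel and cokernel as
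\[
T_yU_F\to T_yM/T_yL .
\]
By transversality it is surjective, with kernel $T_yZ_F$.

The deformation from $\Dcal$ to $\Dcal'$ carries the complex orientation of the invariant kernel of $\Dcal'$ to an orientation of $T_yU_F$. This orientation is continuous in $y\in U_F$. For $y\in F$ we have $\Dcal=\Dcal'$, so there it is the complex orientation. As $U_F$ is connected, it agrees everywhere with the orientation given by Proposition~\ref{prop:closed}. The fixed part of \eqref{eq:ind} is therefore $TL+TU_F-TM$ with its natural orientation, which is the intersection orientation of $TZ_F$.
\end{proof}

Taking $m=1$, we see that the index along $Z_F$ is $n+2k\sum_wwr_w$. So $Z_F$ lies in $\Tcal$ if $F$ is balanced, and is disjoint from $\Tcal$ otherwise.

\subsection{The fixed point formula}

Recall the localization theorem \cite{AB,BV}. The integral of a compactly supported equivariant class over an oriented $S$-manifold equals the integral, over the fixed set, of its restriction divided by the equivariant Euler class of the normal bundle.

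\begin{prop}\label{prop:formula}
For $s=k/m$ and $\alpha\in H_T^*(M^s)$,
\begin{equation}\label{eq:formula}
I_{k,m}(\alpha)=\sum_{F\text{ balanced}}\left\langle\alpha|_F\cdot
\frac{\prod_{w<0}\prod_{sw<j<0}e(E_w,j\theta/s)}{\prod_{w>0}\prod_{0<j\leq sw}e(E_w,j\theta/s)},\ \ell_F\right\rangle .
\end{equation}
\end{prop}

\begin{proof}
Apply the localization theorem on $\Tcal^m$, and let $N$ be the normal bundle of $\Tcal^S$ in $\Tcal^m$. The restriction of $\Theta$ to $V^S$ is the Thom class of $V^S$ times the Euler class $e(V^m/V^S)$. By Lemma~\ref{lem:index}, zero is a regular value of $\sigma\colon\Tcal^S\to V^S$. Its preimage is the union of the $Z_F$ with $F$ balanced. With Lemma~\ref{lem:eta}, this gives
\[
I_{k,m}(\alpha)=\sum_{F\text{ balanced}}\int_{Z_F}\pi_F^*(\alpha|_F)\cdot\frac{e(V^m/V^S)}{e(N)}\cdot\eta .
\]
Along $Z_F$, the oriented virtual bundle $T\Tcal^m-V^m$ is \eqref{eq:index}. Its moving part is $N-V^m/V^S$. The Euler class of $E_w[mj]$ is $e(E_w,mj\hbar)$, and $m\hbar=\theta/s$. The formula follows.
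\end{proof}

The factors in \eqref{eq:formula} are those familiar from shift operators \cite{BMO,Iri}. The extra information carried by an exact Lagrangian is \eqref{eq:constant}.

\subsection{Proof of Theorem~\ref{th:D}}

We prove the following more general statement.

\begin{theo}\label{th:loc}
Under Assumption~\ref{ass}, assertions (1) and (2) of Theorem~\ref{th:D} hold for the classes of Definition~\ref{def:ell}. The constant term of $\Loc_0(\alpha)$ is $\langle\alpha\,\eta,[L]\rangle$. Moreover $\Loc_0=I_{2,1}$, and $d_2=1$ unless all the $\ell_F$ vanish.
\end{theo}

\begin{proof}
Fix $F$ and $\beta\in H^*(F)$. Let $\alpha=(i_F)_!\pi_F^*\beta\in H_T^*(M)$ be the equivariant Gysin image, which is defined because $U_F$ is closed. It vanishes on the other fixed components, since they are disjoint from $U_F$. On $F$ it restricts to $\beta\prod_{w<0}e(E_w,kw\hbar)$. Comparing \eqref{eq:formula} for $m=1$ with \eqref{eq:Gamma}, we get
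\[
I_{k,1}(\alpha)=\begin{cases}\langle\beta\,\Gamma_k,\ell_F\rangle&\text{if $F$ is balanced,}\\0&\text{otherwise.}\end{cases}
\]
The left side is a polynomial in $\hbar$, and the right side is a polynomial in $\hbar^{-1}$. So both are constant. By \eqref{eq:constant} and \eqref{eq:Gysin}, they equal $d_k\langle\beta,\ell_F\rangle$.

This holds for all $\beta$ and $k$, and $d_k$ is odd by Proposition~\ref{prop:odd}. Hence if $\ell_F\neq0$, then $F$ is balanced and $\Gamma_k\cap\ell_F=d_k\ell_F$ for all $k$. Proposition~\ref{prop:algebra} now gives (1), and also $d_2=1$.

Next we simplify \eqref{eq:formula} using Remark~\ref{rem:replace}. When paired with $\ell_F$, the class $e(E_{-w},-y)$ equals $(-1)^{r_w}e(E_w,y)$. For $w>0$, the weights $w$ and $-w$ together therefore contribute the factor
\[
(-1)^{r_w\floor{sw}}\quad\text{if }sw\notin\zz,\qquad
\frac{(-1)^{r_w(sw-1)}}{e(E_w,w\theta)}=\frac{(-1)^{r_w\floor{sw}}}{e(E_{-w},-w\theta)}\quad\text{if }sw\in\zz .
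\]
Now $\floor{-sw}+\floor{sw}$ equals $0$ if $sw\in\zz$, and $-1$ otherwise. So the term of $F$ in $I_{k,m}(\alpha)$ is its term in \eqref{eq:Loc}, multiplied by $(-1)^c$ with
\[
c=\sum_{w>0,\ sw\notin\zz}r_w .
\]
If $\ell_F\neq0$, then $4c$ is the real codimension of the component of $M^s$ containing $F$. Thus $\Loc_s(\alpha)=I_{k,m}(\alpha')$, where $\alpha'$ differs from $\alpha$ by a sign on each component of $M^s$. This proves (2) for $s>0$. The general case follows from $\Loc_{s+2}=\Loc_s$.

For $s=2$ we have $c=0$, so $\Loc_0=\Loc_2=I_{2,1}$. By \eqref{eq:constant}, the constant term of $\Loc_0(\alpha)$ is $d_2\langle\alpha\,\eta,[L]\rangle$. If some $\ell_F$ is nonzero, then $d_2=1$ and we are done. Otherwise $\Loc_0(\alpha)=0$, and then $\langle\alpha\,\eta,[L]\rangle=0$ as well, since $d_2\neq0$.
\end{proof}

\section{Vanishing and rigidity of genera}
\label{sec:genera}

We keep Assumption~\ref{ass}. The argument of this section adapts the method of Bott and Taubes \cite{BT}, see also \cite{HBJ}. Theorem~\ref{th:loc} takes the place of integration over the fixed sets of finite subgroups.

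\subsection{Cancellation of poles}

The function $f_\varphi$ of \eqref{eq:f} is a polynomial in the functions $\varphi^{(i)}(w\theta)$. Its poles are therefore rational multiples of poles of $\varphi$.

To study it near a given point, we write $\epsilon$ for the equivariant parameter in \eqref{eq:Loc}. We also extend $\Loc_s$ degree by degree to the completion $\prod_iH_T^i(M^s)$. By Theorem~\ref{th:loc}, it takes values in $\cc[[\epsilon]]$.

\begin{lemma}\label{lem:zero}
The function $f_\varphi$ is holomorphic at $0$, and $f_\varphi(0)=\langle K_\varphi(TL\otimes\cc)\,\eta,[L]\rangle$.
\end{lemma}

\begin{proof}
Let $\alpha$ be the equivariant class $K_\varphi(TM)$. The function $z\varphi(z)$ is even. By Remark~\ref{rem:replace}, when paired with $\ell_F$ the class $\alpha|_F$ may be replaced by
\[
K_\varphi(TF)\prod_{w<0}\prod_x(w\epsilon+x)\,\varphi(w\epsilon+x).
\]
So $\Loc_0(\alpha)$ is the Laurent expansion of $f_\varphi(\epsilon)$. Now apply Theorem~\ref{th:loc} and use $TM|_L\cong TL\otimes\cc$.
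\end{proof}

For $\eta=1$ this says that $f_\varphi(0)=\varphi(L)$.

\begin{prop}\label{prop:poles}
Let $\nu\in\cc^*$ be such that the set of poles of $\varphi$ on the line $\rr\nu$ is $\zz\nu$. Assume that either
\begin{enumerate}
\item[(i)] $\varphi(z+\nu)=-\varphi(z)$, and $\varphi$ has no zero on $\rr\nu$; or
\item[(ii)] $\varphi(z+\nu)=\varphi(z)$, and the zeros of $\varphi$ on $\rr\nu$ are simple and form the set $(\zz+\frac12)\nu$.
\end{enumerate}
Then $f_\varphi$ is holomorphic at $s\nu$ for every $s\in\qq$.
\end{prop}

\begin{proof}
For $\kappa\in[0,1)$ define a germ $h_\kappa$ at $z=0$ as follows. Put $h_0(z)=z\varphi(z)$, and for $\kappa\neq0$ put
\[
h_\kappa(z)=\begin{cases}
\varphi(\kappa\nu+z)&\text{in case (i),}\\
(-1)^{\floor{2\kappa}}\varphi(\kappa\nu+z)&\text{in case (ii), if }\kappa\neq\frac12,\\
\varphi(\nu/2+z)/z&\text{in case (ii), if }\kappa=\frac12 .
\end{cases}
\]
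These germs are holomorphic and nonzero at $0$. Reading the index modulo $1$, the oddness of $\varphi$ gives $h_{-\kappa}(-z)=h_\kappa(z)$. Choose square roots $\sqrt{h_\kappa}$ with the same symmetry and with $\sqrt{h_0}(0)=1$. For $\kappa=0$ and $\kappa=\frac12$ the symmetry is automatic, since a square root of an even nonvanishing germ is even.

Over $M^s$, split $TM$ into the eigenbundles $N_\kappa$ on which $s\in T$ acts by $e^{2\pi i\kappa}$. Define a completed equivariant class on $M^s$ by
\[
\alpha=\prod_\kappa\prod_z\sqrt{h_\kappa}(z),
\]
where $z$ runs over the equivariant Chern roots of $N_\kappa$. By Remark~\ref{rem:replace}, when paired with $\ell_F$ its restriction may be replaced by
\[
K_\varphi(TF)\prod_{w<0}\prod_xh_{sw}(w\epsilon+x).
\]
We now compute the factor contributed by one root $z=w\epsilon+x$ with $w<0$.

\textbf{Case (i).} In $\Loc_s(\alpha)$ this factor is $(-1)^{\floor{sw}}h_{sw}(z)$ if $sw\notin\zz$, and $(-1)^{sw}h_0(z)/z$ if $sw\in\zz$. Both are equal to $\varphi(sw\nu+z)$. So $\Loc_s(\alpha)$ is the Laurent expansion of $f_\varphi(s\nu+\epsilon)$, and it has no polar part.

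\textbf{Case (ii).} The inclusion $\iota\colon M^s\to M^{2s}$ has normal bundle $N_{1/2}$. We consider $\Loc_{2s}(\iota_!\alpha)$. The restriction of $\iota_!\alpha$ to $F$ contains the Euler class of $N_{1/2}$, which contributes $-z^2$ for each of our roots with $sw\in\zz+\frac12$. The factor of a root is therefore
\[
\begin{cases}
h_0(z)/z&\text{if }sw\in\zz,\\
(-1)\cdot(-z^2)\,h_{1/2}(z)/z&\text{if }sw\in\zz+\frac12,\\
(-1)^{\floor{2sw}}h_{sw}(z)&\text{otherwise.}
\end{cases}
\]
In all three cases it equals $\varphi(sw\nu+z)$. So $\Loc_{2s}(\iota_!\alpha)$ is the Laurent expansion of $f_\varphi(s\nu+\epsilon)$, and again it has no polar part.
\end{proof}

\subsection{Proof of Theorems~\ref{th:A} and \ref{th:B}}

For Theorem~\ref{th:A}, take $\eta=1$. For Theorem~\ref{th:B}, let $\eta$ be any class pulled back from $B\pi_1(L)$. In case (a), the group receives a homomorphism from $SU(2)$ with finite kernel. We use the resulting action of $SU(2)$, whose maximal torus acts nontrivially. Thus Assumption~\ref{ass} holds in every case.

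Take $\varphi(z)=1/(2\sinh(z/2))$. Case (i) of Proposition~\ref{prop:poles}, with $\nu=2\pi i$, shows that $f_\varphi$ is entire. It is also $4\pi i$-periodic.

Since $M$ is connected and the action is nontrivial, every fixed component has a nonzero weight. If $\ell_F\neq0$, then by Theorem~\ref{th:loc} it has a negative one. The function $\varphi$ and all its derivatives tend to zero as $|\operatorname{Re}z|\to\infty$, uniformly in $\operatorname{Im}z$. Hence so does $f_\varphi$, and $f_\varphi=0$ by Liouville's theorem. Lemma~\ref{lem:zero} gives
\[
\langle\Ahat(TL)\,\eta,[L]\rangle=f_\varphi(0)=0 .
\]
The last assertion of Theorem~\ref{th:B} is the case where $\eta$ has degree $n$. \qed

\subsection{Proof of Theorem~\ref{th:E}}

Take $\eta=1$. Let $\wp$ be the Weierstrass function of a lattice $\Omega=\zz\nu_1+\zz\nu_2$, and let $\varphi=\sqrt{\wp-\wp(\nu_1/2)}$. This function has simple poles on $\Omega$ and simple zeros on $\nu_1/2+\Omega$, and no others. It satisfies
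\[
\varphi(z+a\nu_1+b\nu_2)=(-1)^b\varphi(z),\qquad a,b\in\zz .
\]
Every point of $\qq\Omega$ is a rational multiple of a primitive vector $\nu=a\nu_1+b\nu_2$. This vector satisfies (i) if $b$ is odd, and (ii) if $b$ is even. So $f_\varphi$ is entire. It is also $2\Omega$-periodic, hence constant, and Lemma~\ref{lem:zero} identifies the constant with $\varphi(L)$.

For $\varphi=\coth z$, case (ii) applies with $\nu=\pi i$. The function $f_\varphi$ is entire and periodic, and is bounded as $|\operatorname{Re}\theta|\to\infty$. So it is constant too.

For the last assertion, choose $\nu$ satisfying (ii) and take $s=\frac12$. By the proof of Proposition~\ref{prop:poles}, $\varphi(L)=f_\varphi(\nu/2)$ is the constant term of $\Loc_1(\iota_!\alpha)$, where $\iota\colon M^{1/2}\to M$ is the inclusion. The map $\Loc_1$ lowers degrees by $n$. If every component of $M^{1/2}$ has codimension greater than $n$, then $\iota_!\alpha$ lies in degrees greater than $n$, and the constant term vanishes. \qed

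\section{Applications}
\label{sec:applications}

\subsection{Hidden symmetries}

\begin{proof}[Proof of Theorem~\ref{th:C}]
A compact fibrewise star-shaped domain is a Liouville domain in which the zero section is exact. So (1) follows from Theorems~\ref{th:A} and \ref{th:B}.

In (2), all sufficiently high sublevel sets of the Hamiltonian are invariant domains of this kind. The action on one of them is effective, since a descending chain of closed subgroups of $G$ stabilizes.

For (3), let $Y$ be the Stein manifold. By averaging, choose strictly plurisubharmonic functions $\psi_0$ and $\psi_1$ on $Y$ such that $\psi_0$ is invariant under the involution, and $\psi_1$ is exhausting and $G$-invariant. The form $d^c\psi_0$ vanishes on $Q$. Choose $b>\max_Q\psi_1$ and a regular value $b'>b$ of $\psi_1$. Let $W$ be the component of $\{\psi_1\leq b'\}$ containing $Q$. The group $G$ acts on $W$, effectively by analytic continuation.

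For large $C$, the function $\psi=C(\psi_1-b)$ is smaller than $\psi_0$ on $Q$ and larger than $\psi_0$ on $\partial W$. A regularized maximum $\psi'$ of $\psi$ and $\psi_0$ is strictly plurisubharmonic, equal to $\psi_0$ near $Q$, and equal to $\psi$ near $\partial W$. So $Q$ is an exact Lagrangian for $-d^c\psi'$. Moser's argument along the segment from $\psi'$ to $\psi$ carries $Q$ to an exact Lagrangian of the Liouville domain $(W,-d^c\psi)$, on which $G$ acts symplectically. This contradicts Theorem~\ref{th:A} or \ref{th:B}.
\end{proof}

\subsection{Isolated fixed points}

Take $\eta=1$, and assume that the fixed points are isolated and that $n$ is even. Each $\ell_p=\ell_p(L)$ is then an integer. It is the intersection number $L\cdot U_p$ if $p$ has $n/2$ negative weights, and zero otherwise.

\begin{prop}\label{prop:isolated}
For exact spin Lagrangians $L,L'\subset W$,
\[
[L]\cdot[L']=(-1)^{n/2}\sum_p\ell_p(L)\,\ell_p(L').
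\]
Moreover $\chi(L)=\sum_p\ell_p(L)^2$ and $\operatorname{sign}(L)=\sum_p\ell_p(L)$. In particular $|\operatorname{sign}(L)|\leq\chi(L)$.
\end{prop}

\begin{proof}
Form $\Tcal$ for the Lagrangian $L'$, with $k=2$. Let $\alpha=\ev_!\sigma^*\Theta$. This is a compactly supported equivariant class on $M$, and its underlying class is Poincar\'e dual to $d_2[L']$. Let $\delta_p\in H_T^{2n}(M)$ be the equivariant class of the fixed point $p$. By Theorem~\ref{th:loc} for $L'$,
\[
\alpha|_p=\int_M\alpha\,\delta_p=I_{2,1}(\delta_p)=\ell_p(L')\prod_{w>0}(w\theta)^{r_w}.
\]
Now apply Theorem~\ref{th:D} to $L$ and $\alpha$. At each contributing point the weights come in $n/2$ opposite pairs, so
\[
d_2\,[L]\cdot[L']=(-1)^{n/2}\sum_p\ell_p(L)\,\ell_p(L').
\]
Either $d_2=1$, or the right side vanishes and $d_2\neq0$. This proves the first formula. The second follows from $[L]\cdot[L]=(-1)^{n/2}\chi(L)$. The third is Theorem~\ref{th:E} for $\varphi=\coth z$, in the limit $\theta\to-\infty$.
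\end{proof}

\begin{thebibliography}{FOOO}

\bibitem[Abo]{Abo} M.~Abouzaid, \emph{A cotangent fibre generates the Fukaya category}, Adv. Math. 228 (2011).

\bibitem[AMS]{AMS} M.~Abouzaid, M.~McLean and I.~Smith, \emph{Complex cobordism, Hamiltonian loops and global Kuranishi charts}, arXiv:2110.14320.

\bibitem[AS]{AS} M.~Akveld and D.~Salamon, \emph{Loops of Lagrangian submanifolds and pseudoholomorphic discs}, Geom. Funct. Anal. 11 (2001).

\bibitem[AB]{AB} M.~Atiyah and R.~Bott, \emph{The moment map and equivariant cohomology}, Topology 23 (1984).

\bibitem[AH]{AH} M.~Atiyah and F.~Hirzebruch, \emph{Spin-manifolds and group actions}, in Essays on Topology and Related Topics, Springer, 1970.

\bibitem[BV]{BV} N.~Berline and M.~Vergne, \emph{Classes caract\'eristiques \'equivariantes. Formule de localisation en cohomologie \'equivariante}, C. R. Acad. Sci. Paris 295 (1982).

\bibitem[BT]{BT} R.~Bott and C.~Taubes, \emph{On the rigidity theorems of Witten}, J. Amer. Math. Soc. 2 (1989).

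\bibitem[BMO]{BMO} A.~Braverman, D.~Maulik and A.~Okounkov, \emph{Quantum cohomology of the Springer resolution}, Adv. Math. 227 (2011).

\bibitem[BH]{BH} W.~Browder and W.-C.~Hsiang, \emph{$G$-actions and the fundamental group}, Invent. Math. 65 (1982).

\bibitem[Caz]{Caz} G.~Cazassus, \emph{Equivariant Lagrangian Floer homology via cotangent bundles of $EG_N$}, arXiv:2202.10097.

\bibitem[EK]{EK} J.~Eells and N.~Kuiper, \emph{Manifolds which are like projective planes}, Publ. Math. IH\'ES 14 (1962).

\bibitem[FOOO]{FOOO} K.~Fukaya, Y.-G.~Oh, H.~Ohta and K.~Ono, \emph{Lagrangian intersection Floer theory: anomaly and obstruction}, AMS/IP, 2009.

\bibitem[Gro]{Gro} M.~Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. 82 (1985).

\bibitem[HLS]{HLS} K.~Hendricks, R.~Lipshitz and S.~Sarkar, \emph{A simplicial construction of $G$-equivariant Floer homology}, Proc. Lond. Math. Soc. 121 (2020).

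\bibitem[HBJ]{HBJ} F.~Hirzebruch, T.~Berger and R.~Jung, \emph{Manifolds and modular forms}, Vieweg, 1992.

\bibitem[HS]{HS} F.~Hirzebruch and P.~Slodowy, \emph{Elliptic genera, involutions, and homogeneous spin manifolds}, Geom. Dedicata 35 (1990).

\bibitem[HL]{HL} S.~Hu and F.~Lalonde, \emph{A relative Seidel morphism and the Albers map}, Trans. Amer. Math. Soc. 362 (2010).

\bibitem[HLL]{HLL} S.~Hu, F.~Lalonde and R.~Leclercq, \emph{Homological Lagrangian monodromy}, Geom. Topol. 15 (2011).

\bibitem[Iri]{Iri} H.~Iritani, \emph{Shift operators and toric mirror theorem}, Geom. Topol. 21 (2017).

\bibitem[KL]{KL} S.~Katz and C.-C.~M.~Liu, \emph{Enumerative geometry of stable maps with Lagrangian boundary conditions and multiple covers of the disc}, Adv. Theor. Math. Phys. 5 (2001).

\bibitem[KLZ]{KLZ} Y.~Kim, S.-C.~Lau and X.~Zheng, \emph{$T$-equivariant disc potential and SYZ mirror construction}, Adv. Math. 430 (2023).

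\bibitem[Lan]{Lan} E.~Landau, \emph{Sur les conditions de divisibilit\'e d'un produit de factorielles par un autre}, Nouv. Ann. Math. (3) 19 (1900).

\bibitem[LLL]{LLL} S.-C.~Lau, N.~C.~Leung and Y.-L.~L.~Li, \emph{Equivariant Lagrangian correspondence and a conjecture of Teleman}, arXiv:2312.13926.

\bibitem[Li]{Li} Y.~Li, \emph{Nonexistence of exact Lagrangian tori in affine conic bundles over $\cc^n$}, arXiv:2104.10050.

\bibitem[LJ]{LJ} T.~Liebenschutz-Jones, \emph{An intertwining relation for equivariant Seidel maps}, arXiv:2010.03342.

\bibitem[MS]{MS} D.~McDuff and D.~Salamon, \emph{$J$-holomorphic curves and symplectic topology}, 2nd ed., AMS, 2012.

\bibitem[MT]{MT} D.~McDuff and S.~Tolman, \emph{Topological properties of Hamiltonian circle actions}, Int. Math. Res. Pap. (2006).

\bibitem[Por]{Por} N.~Porcelli, \emph{Families of relatively exact Lagrangians, free loop spaces and generalised homology}, arXiv:2202.09677.

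\bibitem[SC]{SC} J.~Sampietro Christ, \emph{Equivariant Floer homology is isomorphic to reduced Floer homology}, arXiv:2505.02647.

\bibitem[Sei]{Sei} P.~Seidel, \emph{$\pi_1$ of symplectic automorphism groups and invertibles in quantum homology rings}, Geom. Funct. Anal. 7 (1997).

\bibitem[SS]{SS} P.~Seidel and J.~Solomon, \emph{Symplectic cohomology and $q$-intersection numbers}, Geom. Funct. Anal. 22 (2012).

\bibitem[Tel]{Tel} C.~Teleman, \emph{Gauge theory and mirror symmetry}, Proceedings of the ICM, Seoul, 2014.

\bibitem[Wit]{Wit} E.~Witten, \emph{The index of the Dirac operator in loop space}, Lecture Notes in Math. 1326, Springer, 1988.

\end{thebibliography}

\end{document}
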